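# Effective Resistance and the Fluctuations of Random Linear Extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the fluctuations of a uniformly random linear extension of an arbitrary finite poset. We turn the Hasse diagram into an electrical network and show that its Green function dominates the covariance of the positions, with the optimal constant. The main ingredient is a covariance inequality for logconcave measures whose potential is a sum of convex functions. It remains informative for hard constraints, where the Brascamp–Lieb inequality gives nothing. We obtain the following consequences.

- For every poset, the variance of an element's position is at most an effective resistance. The bound is asymptotically exact for disjoint unions of long chains of equal length.
- For an $n$-element poset of width $w$, the variances sum to at most $(w-1)n(n+1)/2$. This is tight up to a factor of $6$ whenever $w$ divides $n$. In particular, a sequence of posets has a deterministic limit shape exactly when $w=o(n)$.
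- In the Boolean lattice on $d$ points, the position of a $k$-set has standard deviation $\Theta(\binom dk)$ for every $0<k<d$. When $\min(k,d-k)\to\infty$, it is asymptotically uniform on the block that the $k$-sets occupy in an order sorted by size.

## 1 Introduction

Since Stanley's proof that the position of an element in a random linear extension has a logconcave law [Sta81], convex geometry has been a main tool in the study of linear extensions. Logconcavity controls the shape of this law but not its scale. The scale is well understood for Young diagrams, where hook formulas and determinantal structure are available. For general posets, most attention has gone to lower bounds, because large fluctuations produce balanced pairs [KS84, AK25a, AK25b].

This paper addresses the opposite question: *how large can the fluctuations be, and which feature of the poset controls them?*

A natural guide is the theory of random surfaces. A random linear extension is the order type of a field on the Hasse diagram whose increments are constrained to be nonnegative. For fields with a uniformly convex interaction, the Brascamp–Lieb inequality bounds variances by effective resistances [BL76, BLL75]. An order constraint has no curvature, so that argument does not apply. Our work has two parts.

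1. We identify the resistance of an order constraint. It is the mean gap across the constraint, divided by the probability that the constraint is tight. We prove that this network dominates the covariance in every poset (Theorem 1).
2. The tightness probabilities form a unit flow. We use this flow to bound the resistances without knowing them exactly (Corollary 1 and Theorem 2).

### 1.1 Our results

Let $P$ be a poset with $n$ elements, and adjoin a least element $\bot$ and a greatest element $\top$. Let $f:P\to[n]$ be a uniformly random linear extension, with $f(\bot)=0$ and $f(\top)=n+1$. Write $h(v)=\mathbb E f(v)$. An *edge* $e=(u,v)$ is a cover relation $u\lessdot v$ of the enlarged poset.

**Definition 1 (Extension network).** For an edge $e=(u,v)$, set
$$p_e=\Pr[f(v)=f(u)+1],\qquad \Delta_e=h(v)-h(u),\qquad r_e=\Delta_e/p_e .$$
The extension network is the Hasse diagram with resistances $r_e$. A function $J$ on the edges is a *flow with demand* $\theta\in\mathbb R^{P\cup\{\top\}}$ if
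$$\sum_{e=(u,v)}J_e(z_v-z_u)=\sum_v\theta_vz_v\qquad\text{for all $z$ with }z_\bot=0 .$$

Every cover pair is adjacent in some linear extension, so $p_e>0$.

**The resistance bound.** We prove our main result in Section 3.

**Theorem 1.** *For every finite poset and every flow $J$ with demand $\theta$,*
$$\operatorname{Var}\Big(\sum_v\theta_vf(v)\Big)+\sum_{u,v}\theta_u\theta_v\,\mathbb E\min\{f(u),f(v)\}\ \le\ \sum_e r_eJ_e^2. \tag{1}$$
*In particular, if $R(v)$ is the effective resistance between $v\in P$ and $\{\bot,\top\}$, then*
$$\operatorname{Var}f(v)\ \le\ R(v)-\frac{h(v)(n+1-h(v))}{n+1}. \tag{2}$$

The constants are optimal. Let $P$ be a disjoint union of $w$ chains of length $\ell$, so that $n=w\ell$. Every edge has $p_e=1/w$ and $\Delta_e=(n+1)/(\ell+1)$. For the $j$th element of a chain, the right side of (2) equals
$$(w-1)(n+1)\,\frac{j(\ell+1-j)}{(\ell+1)^2}. \tag{3}$$
The number of elements of other chains that precede this element is beta-binomial with parameters $(n-\ell;\,j,\,\ell+1-j)$. Its variance is exactly $\ell/(\ell+2)$ times (3).

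**Posets of given width.** The *window* of $v\in P$ is
$$W_v=\min_{u>v}f(u)-\max_{u<v}f(u)-1.$$
It counts the slots in which $v$ can be inserted, given the order of the other elements. The *width* of $P$ is the size of its largest antichain.

**Corollary 1.** *For every $v\in P$,*
$$\operatorname{Var}f(v)\le(\mathbb EW_v-1)\,\frac{h(v)(n+1-h(v))}{n+1}.$$
*If $P$ has width $w$, then*
$$\frac{w^3-w}{12}\ \le\ \sum_{v\in P}\operatorname{Var}f(v)\ \le\ \frac{(w-1)n(n+1)}2 .$$

For $w$ equal chains, summing the exact variances gives $\frac{\ell}{6(\ell+1)}(w-1)n(n+1)$. The upper bound is therefore within a factor of $6$ of the extremal value.

Say that a sequence of posets has a *deterministic limit shape* if $\frac1n\sum_v\mathbb E\big((f(v)-h(v))/n\big)^2\to0$. By Corollary 1, this happens if and only if $w=o(n)$.

**The Boolean lattice.** Let $B_d$ be the poset of subsets of $[d]$. Put $N_k=\binom dk$ and $S_k=\sum_{j\le k}N_j$. If the sets are sorted by size, the $k$-sets occupy the *block* $\{S_{k-1}+1,\dots,S_k\}$.

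**Theorem 2.** *Let $0<k<d$, and let $u\in B_d$ be a $k$-set.*

1. *We have $S_{k-1}<h(u)\le S_k$ and $(N_k^2-1)/12\le\operatorname{Var}f(u)\le5N_k^2$.*
2. *The average position of all the $k$-sets has variance at most $2N_k$.*
3. *The law of $f(u)$ is within total variation distance $O(\min(k,d-k)^{-1/4})$ of the uniform law on its block.*

**Sums of convex potentials.** Theorem 1 rests on the following inequality, which we prove in Section 5.

**Theorem 3.** *Let $V=U_0+U_1+\dots+U_s$ on $\mathbb R^m$, where each $U_i$ is smooth and convex with bounded Hessian. Assume that $\nabla^2V\succeq cI$ for some $c>0$, and that $U_1,\dots,U_s$ are not affine. Let $X$ have density proportional to $e^{-V}$, with mean $\bar x$ and covariance $\Sigma$. Set*
$$D_i=\mathbb E\langle\nabla U_i(X),X-\bar x\rangle.$$
*Then $D_i>0$ for $i\ge1$. For every $z\in\mathbb R^m$, and every $F\in L^2$ orthogonal to all affine functions,*
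$$\sum_{i=1}^s\frac{(\mathbb E\,U_iF)^2}{D_i}\le\mathbb E(F-\partial_zV)^2. \tag{4}$$
*Consequently,*
$$\sum_{i=1}^s\frac{\big(\mathbb E\,\partial_zU_i-\operatorname{Cov}(U_i,\langle\Sigma^{-1}z,X\rangle)\big)^2}{D_i}\le z^\top\Sigma^{-1}z. \tag{5}$$

Taking $z=0$ in (4) shows that $U_i$, after subtracting its best affine approximation, has variance at most $D_i$. Since $\sum_{i\ge0}D_i=m$, this is a summand-by-summand relative of the varentropy bound [Ngu14].

### 1.2 Previous work

**General posets.** Our continuous model is a conical version of Stanley's order polytope [Sta86]. Positive correlations in that model go back to Shepp [She82]. Aires and Kahn [AK25a, AK25b] relate variance to windows, width and range in their work on the Kahn–Saks conjecture. The lower bounds in Corollary 1 and Theorem 2 are elementary statements of that kind, and we claim no novelty for them. The flow property of $p$ is the recurrence of Edelman, Hibi and Stanley [EHS89]. To our knowledge, no resistance bound for general posets was previously known.

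**Young diagrams and the Boolean lattice.** Limit shapes for square Young tableaux were found by Pittel and Romik [PR07], using the hook formula. For the Boolean lattice, Sha and Kleitman [SK87] and Brightwell and Tetali [BT03] bounded the number of linear extensions. The latter showed that its logarithm is $\sum_k\log N_k!+O(2^d\log d/d)$. This error term exceeds $N_k$ once $|k-d/2|$ is a large multiple of $\sqrt{d\log d}$, so it does not resolve those ranks. Theorem 2 applies to every rank.

**Covariance bounds without curvature.** Magazinov and Peled [MP22] extended Brascamp–Lieb type variance bounds to a class of potentials that are not uniformly convex. The matrix in our Proposition 1 is the analogue, for an exponential measure on a cone, of the ellipsoid of Lutwak, Yang and Zhang [LYZ00]. The recent proofs of the Kannan–Lovász–Simonovits conjecture (see [BKL26]) bound the variance of a Lipschitz function in terms of the covariance matrix. Our task is to bound that matrix itself.

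**Moment maps.** Section 5 uses the moment map of Cordero-Erausquin and Klartag [CK15], and the associated diffusion studied by Klartag [Kla14]. The method of that section is not ours. Testing against a double divergence, and controlling the result by a tensor Bochner estimate, comes from OpenAI's proof of the logarithmic Brunn–Minkowski conjecture for symmetric bodies [Ope26]. Letwin [Let26] uses related identities. We carry out the computation in full for non-symmetric measures. The additional step is the free vector $z$ in (4), which produces the covariance bound (5).

### 1.3 Technical overview

Place the elements at the points of a Poisson process, in the order given by $f$. The resulting vector $x$ has an exponential density on a polyhedral cone, and its covariance is the left side of (1). Each edge contributes one wall of the cone. The density of $x$ on that wall is $p_e$, and the mean slack of the wall is $\Delta_e$.

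We replace each wall by a steep convex penalty and apply (5). As the penalty becomes steeper, its mean force tends to $p_e$ and the quantity $D_e$ tends to $p_e\Delta_e$. Its covariance with linear functions tends to zero. Each wall therefore contributes conductance $p_e^2/(p_e\Delta_e)=1/r_e$.

For the applications we construct flows from random maximal chains. The limit law in Theorem 2 needs one more step. The resistance bound shows that the sets covered by a given set are nearly uncorrelated, so some of them are likely to reach the end of their block. This forces the given set to come after that block.

### 1.4 Limitations

Theorem 1 is one-sided, and we do not prove a matching lower bound for general posets. Its resistances involve $p$ and $h$, which must be bounded through symmetry or through the flow property. We do not expect the exponent $1/4$ in Theorem 2 to be optimal.

### 1.5 Roadmap

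Section 2 collects notation and standard facts. Section 3 proves Theorem 1, assuming Theorem 3. Section 4 proves Corollary 1 and Theorem 2. Section 5 proves Theorem 3.

## 2 Preliminaries

### 2.1 Notation

We write $e(P)$ for the number of linear extensions of $P$, and $t_\pm=\max(\pm t,0)$. For $x\in\mathbb R^{P\cup\{\top\}}$ we set $x_\bot=0$. For an edge $e=(u,v)$ we set $s_e(x)=x_v-x_u$.

The *cone measure* $\mu$ of $P$ has density
$$e(P)^{-1}\exp(-x_\top)\,\mathbf 1\{s_e(x)\ge0\text{ for all }e\}.$$
The cone is a union of $e(P)$ simplicial cones, one for each linear extension, and each has the same mass. Hence $x\sim\mu$ can be generated as $x_v=E_1+\dots+E_{f(v)}$, where the $E_j$ are independent standard exponentials. It follows that
$$\mathbb Ex_v=h(v),\qquad \operatorname{Cov}(x_u,x_v)=\operatorname{Cov}(f(u),f(v))+\mathbb E\min\{f(u),f(v)\}. \tag{6}$$

### 2.2 Technical facts

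**Fact 1 (Prékopa, Grünbaum; see [LV07]).** Marginals of logconcave functions are logconcave. A real logconcave random variable lies on each side of its mean with probability at least $1/e$.

**Fact 2 ([KR80], [New80]).** A density satisfying $\rho(x\vee y)\rho(x\wedge y)\ge\rho(x)\rho(y)$ has associated coordinates. For associated square-integrable $X_1,X_2$ and a $1$-Lipschitz function $\phi$,
$$|\operatorname{Cov}(\phi(X_1),\phi(X_2))|\le\operatorname{Cov}(X_1,X_2).$$
The cone measure satisfies the hypothesis, because its support is a sublattice.

**Fact 3 (Moment map).** Let $e^{-V}$ be a centered probability density on $\mathbb R^m$, with $V$ smooth and $\nabla^2V\succeq cI$. There is a smooth convex function $\psi$ on $\mathbb R^m$ with $\nabla^2\psi\succeq cI$ and
$$\log\det\nabla^2\psi(x)=-V(x)+\langle x,\nabla\psi(x)\rangle-\psi(x). \tag{7}$$

Here $\psi$ is the Legendre transform of the moment potential $\varphi$, whose gradient pushes $e^{-\varphi}$ forward to $e^{-V}$ [CK15]. The bound $\nabla^2\varphi\preceq c^{-1}I$ is in [Fat19], following [Kla14]. Smoothness follows from the regularity of optimal transport between positive densities on $\mathbb R^m$ [CF19], by bootstrapping.

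**Fact 4 ([Che73]).** On a complete Riemannian manifold with a smooth positive measure, every power of the weighted Laplacian is essentially self-adjoint on $C_c^\infty$.

## 3 The resistance bound

We begin with two exact identities. Let
$$q_v=\mathbb E[1/W_v]=\frac{e(P\setminus v)}{e(P)},\qquad m_e=\mathbb E\big[f(u)\,\mathbf 1\{f(v)=f(u)+1\}\big]\quad\text{for }e=(u,v).$$

**Lemma 1.** *For every $v\in P$,*
$$\sum_{e\text{ into }v}p_e=\sum_{e\text{ out of }v}p_e=q_v,\qquad \sum_{e\text{ out of }v}m_e-\sum_{e\text{ into }v}m_e=1.$$
*Thus $p$ is a unit flow from $\bot$ to $\top$.*

*Proof.* Given the order of the other elements, $f(v)$ is uniform on an interval $\{j_0,\dots,j_1\}$ of length $W_v$. The element $v$ immediately follows a lower cover exactly when $f(v)=j_0$. It immediately precedes an upper cover exactly when $f(v)=j_1$.

Each of these events has conditional probability $1/W_v$, which gives the first identity. The second difference has conditional value $(j_1-(j_0-1))/W_v=1$. Finally, exactly one edge out of $\bot$ is tight in every linear extension, so the flow has value $1$. ∎

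Next we soften the walls. For $\beta\ge4$, define
$$U(s)=\log(1+e^{-\beta s}),\qquad U_e(x)=U(s_e(x)),\qquad V_\beta(x)=x_\top+\frac{\|x\|_2^2}\beta+\sum_eU_e(x).$$
Let $\mathbb E_\beta$ denote expectation under the density proportional to $e^{-V_\beta}$. Theorem 3 applies to this potential, with $U_0=x_\top+\|x\|_2^2/\beta$. Let $D_e$ be the quantity that it attaches to $U_e$.

**Lemma 2.** *As $\beta\to\infty$, all moments under $\mathbb E_\beta$ converge to those of $\mu$. Moreover,*
$$\operatorname{Cov}_\beta(U_e,x)\to0,\qquad \mathbb E_\beta U'(s_e)\to-p_e,\qquad D_e\to p_e\Delta_e .$$

*Proof.* Along a maximal chain $C$ from $\bot$ to $\top$ we have $x_\top=\sum_{e\in C}s_e$. Hence
$$x_\top+2\sum_{e\in C}(s_e)_-=\sum_{e\in C}|s_e|.$$
Every element lies on such a chain, so
$$x_\top+2\sum_e(s_e)_-\ge\|x\|_\infty. \tag{8}$$
Since $U(s)\ge\beta s_-$ and $Ue^{-U}\le e^{-U/2}$, both $e^{-V_\beta}$ and $U_ee^{-V_\beta}$ are at most $e^{-\|x\|_\infty}$. Almost everywhere, the first tends to $e^{-x_\top}$ times the indicator of the cone, and the second tends to $0$. Dominated convergence gives the claims about moments and about $\operatorname{Cov}_\beta(U_e,x)$.

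For the remaining claims, note that $-U'(s)e^{-U(s)}=\beta\kappa(\beta s)$, where $\kappa(t)=e^{-t}/(1+e^{-t})^2$ is a probability density bounded by $e^{-|t|}$. For $e=(u,v)$, replace the coordinate $x_v$ by $t=\beta s_e$. By (8), the integrand of $-\int U'(s_e)e^{-V_\beta}$ is then at most $e^{-|t|/2}e^{-\|x'\|_\infty}$, where $x'$ denotes the other coordinates.

No other $s_{e'}$ vanishes identically on the hyperplane $x_u=x_v$. So the integral converges to the integral of $e^{-x_\top}$ over the face $x_u=x_v$ of the cone. That integral is the number of linear extensions in which $v$ immediately follows $u$. Dividing by $e(P)$ gives $p_e$.

The same bound gives $\mathbb E_\beta[s_eU'(s_e)]=O(1/\beta)$. Therefore $D_e=\mathbb E_\beta[U'(s_e)(s_e-\mathbb E_\beta s_e)]\to p_e\Delta_e$. ∎

**Proposition 1.** *Let $\Sigma$ be the covariance of $\mu$. For all $z$ with $z_\bot=0$,*
$$\sum_e\frac{s_e(z)^2}{r_e}\le z^\top\Sigma^{-1}z.$$

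*Proof.* Apply (5) to $V_\beta$, using $\partial_zU_e=U'(s_e)\,s_e(z)$. By Lemma 2, the term for $e$ converges to $(p_es_e(z))^2/(p_e\Delta_e)$. The right side converges to $z^\top\Sigma^{-1}z$. ∎

*Proof of Theorem 1.* Take $z=\Sigma\theta$. By the definition of a flow, Cauchy–Schwarz and Proposition 1,
$$\theta^\top\Sigma\theta=\sum_eJ_es_e(z)\le\Big(\sum_er_eJ_e^2\Big)^{1/2}(\theta^\top\Sigma\theta)^{1/2}.$$
Together with (6), this proves (1).

Now let $J$ be a unit flow from $\{\bot,\top\}$ to $v$. Its demand is $\mathbf 1_v-\lambda\mathbf 1_\top$ for some real $\lambda$. The left side of (1) is then
$$\operatorname{Var}f(v)+h(v)-2\lambda h(v)+\lambda^2(n+1)\ \ge\ \operatorname{Var}f(v)+h(v)-\frac{h(v)^2}{n+1}.$$
By Thomson's principle, the least energy $\sum_e r_eJ_e^2$ of such a flow is $R(v)$. This proves (2). ∎

We will also need to bound the gaps $\Delta_e$. The next lemma is a form of the subspace concentration inequality of Henk and Linke [HL14].

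**Lemma 3.** *Let $A\subseteq P$. The sum of $p_e\Delta_e$ over the edges with both ends in $A\cup\{\bot\}$ is at most $|A|$.*

*Proof.* Let $V_1$ be the sum of $U_e$ over these edges. By Fact 1, the marginal density of $x_A$ under $\mathbb E_\beta$ is $e^{-V_1-\Phi}$ with $\Phi$ convex. Integration by parts gives
$$\mathbb E_\beta\langle\nabla V_1+\nabla\Phi,\,x_A-\bar x_A\rangle=|A|.$$
Since $\nabla\Phi$ is monotone,
$$\mathbb E_\beta\langle\nabla\Phi(x_A),x_A-\bar x_A\rangle=\mathbb E_\beta\langle\nabla\Phi(x_A)-\nabla\Phi(\bar x_A),x_A-\bar x_A\rangle\ge0.$$
So the $D_e$ of these edges sum to at most $|A|$. Now apply Lemma 2. ∎

## 4 Fluctuation bounds for structured posets

### 4.1 Windows and width: proof of Corollary 1

By Lemma 1, there is a random maximal chain $\Gamma$ that contains each edge $e$ with probability $p_e$. It contains $v$ with probability $q_v$.

Put $J_e=\Pr[e\in\Gamma\mid v\in\Gamma]$, so that $J_e\le p_e/q_v$. On the edges below $v$, this is a unit flow from $\bot$ to $v$. Its energy is
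$$\sum_{e\text{ below }v}\frac{J_e^2\Delta_e}{p_e}\le\frac1{q_v}\sum_{e\text{ below }v}J_e\Delta_e=\frac{h(v)}{q_v}.$$
Likewise, the edges above $v$ carry a unit flow between $v$ and $\top$ of energy at most $(n+1-h(v))/q_v$. The two edge sets are disjoint. Combining the flows in parallel gives
$$R(v)\le\frac{h(v)(n+1-h(v))}{(n+1)\,q_v}.$$
Jensen's inequality gives $1/q_v\le\mathbb EW_v$, so the first claim follows from (2).

For a chain $v_1<\dots<v_\ell$ in $P$, set $v_0=\bot$ and $v_{\ell+1}=\top$. Then $W_{v_i}-1\le f(v_{i+1})-f(v_{i-1})-2$. Telescoping gives $\sum_i(W_{v_i}-1)\le2(n-\ell)$.

By Dilworth's theorem, $P$ can be partitioned into $w$ chains. Hence $\sum_v(W_v-1)\le2(w-1)n$. Since $h(v)(n+1-h(v))\le(n+1)^2/4$, the upper bound on the total variance follows.

For the lower bound, $f(v)$ is conditionally uniform on its window. Therefore
$$\operatorname{Var}f(v)\ge\frac{\mathbb EW_v^2-1}{12}\ge\frac{q_v^{-2}-1}{12}. \tag{9}$$
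The chain $\Gamma$ meets an antichain $A$ at most once, so $\sum_{v\in A}q_v\le1$. If $|A|=w$, convexity gives $\sum_{v\in A}q_v^{-2}\ge w^3$. ∎

### 4.2 The Boolean lattice: proof of Theorem 2, parts 1 and 2

Complementation reverses the order, so we may assume $1\le k\le d/2$. Write $N=N_k$.

Permutations of $[d]$ act transitively on each rank, and on the edges between two consecutive ranks. So by Lemma 1, an $i$-set has $q_v=1/N_i$, and each of the $iN_i$ edges between ranks $i-1$ and $i$ has $p_e=1/(iN_i)$.

Let $h_i$ be the mean position of an $i$-set. Applying Lemma 3 to the sets of size at most $i$ gives $h_i\le S_i$. The same argument in the reversed order gives $h_i>S_{i-1}$. In particular,
$$h_i-h_{i-1}\le N_i+N_{i-1}\le2N\qquad(1\le i\le k). \tag{10}$$

**Lemma 4.** *Let $Z$ be a set of size $\ell\ge k$, and let $y_Z$ be the average of $x_u$ over the $k$-subsets $u$ of $Z$. Under $\mu$,*
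$$\operatorname{Var}y_Z\le1+2N^2\sum_{i=1}^k\binom\ell i^{-1}.$$

*Proof.* Start at $\bot$, move to $\emptyset$, and then add $k$ elements of $Z$ in a uniformly random order. Let $J_e$ be the probability of using $e$. This is a flow whose demand is uniform on the $k$-subsets of $Z$.

The first edge has resistance $1$. Between ranks $i-1$ and $i$, the flow is spread evenly over $i\binom\ell i$ edges, each of resistance $iN_i(h_i-h_{i-1})$. By (10), these edges contribute energy at most $2N^2/\binom\ell i$. Now apply (1) and (6). ∎

For $\ell=k$, the sum in Lemma 4 is at most $2$. So $\operatorname{Var}f(u)\le\operatorname{Var}x_u\le5N^2$. The lower bound is (9). This proves part 1.

For part 2, let $\bar f$ be the average position of the $k$-sets. Apply (1) to the flow $p$ restricted to the edges up to rank $k$. Its demand is uniform on the $k$-sets, and its energy is $\sum p_e\Delta_e=h_k$. Writing $\min\{a,b\}=(a+b-|a-b|)/2$, we obtain
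$$\operatorname{Var}\bar f\le\frac1{2N^2}\sum_{|u|=|u'|=k}\mathbb E|f(u)-f(u')|\le\frac12\sqrt{2\cdot5N^2}\le2N. \qquad ∎$$

### 4.3 The limit law: proof of Theorem 2, part 3

We first record a fact that holds in every poset. For $v\in P$, put
$$a_v=\max_{u\lessdot v}x_u,\qquad b_v=\min_{v\lessdot u}x_u,\qquad \omega_v=b_v-a_v.$$
Under $\mu$, given the other coordinates, $x_v$ is uniform on $[a_v,b_v]$.

Let $\mu_v$ be the cone measure of $P\setminus v$. The law of the other coordinates under $\mu$ has density $q_v\omega_v$ with respect to $\mu_v$. Hence $\mathbb E_{\mu_v}\omega_v=1/q_v$. Also, the density of $x_v$ under $\mu$ is at most $\mathbb E_\mu[1/\omega_v]=q_v$.

**Lemma 5.** *If an event $\mathcal A$ does not depend on $x_v$, then $\mu_v(\mathcal A)\le3\sqrt{\mu(\mathcal A)}$.*

*Proof.* The function $\omega_v$ is concave and nonnegative on the cone. So $t\mapsto\mu_v(\omega_v\ge t)$ is logconcave and equals $1$ at $t=0$.

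Fix $s>0$ and let $\epsilon=\mu_v(\omega_v<s)$. Logconcavity gives $\mu_v(\omega_v\ge t)\le e^{-\epsilon t/s}$ for $t\ge s$. Integrating gives $1/q_v\le2s/\epsilon$, that is, $\epsilon\le2q_vs$. Hence
$$\mu_v(\mathcal A)\le2q_vs+\frac{\mu(\mathcal A)}{q_vs}.$$
Optimizing over $s$ proves the claim. ∎

Return to $B_d$ with $k\le d/2$, and let $u$ be a $k$-set. The proof has four steps.

**Step 1: contact positions.** Fix an edge $(u',v')$ between ranks $i$ and $i+1$. Draw $f$ conditioned on $f(v')=f(u')+1$, and let $\xi_i=E_1+\dots+E_{f(u')}$.

Summing the second identity of Lemma 1 over all sets of size at most $i$ shows that the $m_e$ of the edges between ranks $i$ and $i+1$ sum to $S_i$. Their $p_e$ sum to $1$. By symmetry, $\mathbb E\xi_i=S_i$.

Linear extensions of $P\setminus v'$ correspond bijectively to linear extensions of $P$ in which $v'$ immediately follows a lower cover. So by symmetry, $\xi_i$ has the law of $a_{v'}$ under $\mu_{v'}$. In the same way, it has the law of $b_{u'}$ under $\mu_{u'}$.

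Finally, $\xi_i$ is logconcave. Indeed, it has the law of $x_{u'}$ under $\mu_{v'}$ restricted to the convex set $\{x_{u'}=a_{v'}\}$.

**Step 2: local averages.** Let $v$ be a $(k+1)$-set. For $\ell=k+1$, the sum in Lemma 4 is at most $4/(k+1)$. Since $N\ge k+1$, the average of $x$ over the $k+1$ lower covers of $v$ has variance at most $9N^2/(k+1)$.

The same bound holds for the average over the $d-k+1$ upper covers of a $(k-1)$-set. Both families are exchangeable, with the same variance and the same pairwise covariance, and the second family is at least as large.

By Fact 2, both bounds remain true when each coordinate is replaced by its image under a fixed $1$-Lipschitz function.

**Step 3: the two tails.** Let $\gamma=\mu(x_u>S_k)$. The density of $x_u$ is at most $1/N$, so $\mathbb E(x_u-S_k)_+\ge\gamma^2N/2$.

If $a_v\le S_k$, then the average of $(x_{u'}-S_k)_+$ over the lower covers $u'$ of $v$ is zero. By Step 2 and Chebyshev's inequality,
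$$\mu(a_v\le S_k)\le\frac{36}{(k+1)\gamma^4}.$$
Combining Fact 1, Step 1 and Lemma 5 gives
$$\frac1e\le\Pr[\xi_k\le S_k]=\mu_v(a_v\le S_k)\le\frac{18}{\sqrt{k+1}\,\gamma^2}.$$
Thus $\gamma\le7k^{-1/4}$.

For the other tail, take a $(k-1)$-set $u'$ and run the same argument with the function $(S_{k-1}-x)_+$, the event $\{b_{u'}\ge S_{k-1}\}$ and the variable $\xi_{k-1}$. This gives $\mu(x_u<S_{k-1})\le7k^{-1/4}$.

**Step 4: discrete positions.** Put $\delta=k^{-1/4}$. We have $\mathbb E(x_u-f(u))^2=h_k\le(k+1)N$ and $N\ge2^k$. So
$$\Pr[\,|x_u-f(u)|>\delta N\,]\le\frac{k+1}{\delta^2N}=O(\delta).$$
Each value of $f(u)$ has probability at most $q_u=1/N$. Hence the integers outside the block but within distance $\delta N$ of $[S_{k-1},S_k]$ have total probability $O(\delta)$. With Step 3, it follows that $f(u)$ lies outside its block with probability $O(\delta)$.

The block has $N$ points, each of probability at most $1/N$. So the probability of leaving the block is exactly the total variation distance to the uniform law. ∎

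## 5 Sums of convex potentials: proof of Theorem 3

### 5.1 The moment map diffusion

Translate so that $\bar x=0$, and normalize $V$ so that $e^{-V}$ is a probability density. Take $\psi$ from Fact 3, and put $g=\nabla^2\psi$ and $\tau=g^{-1}\preceq c^{-1}I$. Subscripts on functions denote partial derivatives, and repeated indices are summed.

Let $\delta_a=\partial_a-V_a$. This is the negative adjoint of $\partial_a$ in $L^2(e^{-V})$. Differentiating (7), and differentiating $\tau=g^{-1}$, give
$$\tau^{ij}\psi_{ijk}=-V_k+g_{kj}x^j,\qquad \partial_k\tau^{ij}=-\tau^{ia}\psi_{abk}\tau^{bj}. \tag{11}$$
Together these imply $\delta_j\tau^{ij}=-x^i$. Integration by parts then gives
$$D_i=\mathbb E\operatorname{tr}(\tau\nabla^2U_i), \tag{12}$$
which is positive when $U_i$ is not affine. The weighted Laplacian of the metric $g$ is
$$Lu=\delta_i(\tau^{ij}u_j)=\tau^{ij}u_{ij}-x^ju_j.$$

For $u\in C_c^\infty(\mathbb R^m)$, define
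$$H=\nabla^2u,\qquad B=\tau H\tau,\qquad Y=\tau\nabla(L+1)u,\qquad F=L(L+1)u .$$
Using (11),
$$\partial_k(L+1)u=\tau^{ij}u_{ijk}-B^{ab}\psi_{abk}-x^jH_{jk}.$$
Expanding $\delta_aB^{ak}$ with $\delta_a\tau^{ai}=-x^i$ gives $\tau$ applied to the same three terms. Therefore
$$\delta_aB^{ak}=Y^k,\qquad\delta_kY^k=F,\qquad\mathbb E[\phi F]=\mathbb E\operatorname{tr}(B\nabla^2\phi)\quad\text{for smooth }\phi. \tag{13}$$

**Lemma 6.** *These functions $F$ are dense in the orthogonal complement of the affine functions in $L^2(e^{-V})$.*

*Proof.* By (13), each $F$ is orthogonal to the affine functions. Conversely, suppose that $G\in L^2$ is orthogonal to every such $F$. We show that $G$ is affine.

The metric $g\succeq cI$ is complete. By Fact 4, $C_c^\infty$ is a core for the self-adjoint operator $L(L+1)$, so $G$ lies in its kernel. Choose $u^{(j)}\in C_c^\infty$ converging to $G$ in the graph norm. By (13),
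$$\mathbb E\operatorname{tr}\big((\tau\nabla^2u^{(j)})^2\big)=\mathbb E[u^{(j)}L(L+1)u^{(j)}]\to0.$$
Hence the distributional Hessian of $G$ vanishes. ∎

### 5.2 A tensor estimate

Let $M^k_a=\partial_aY^k$, and let $Q=\operatorname{tr}(\nabla^2V\,\tau H\tau H\tau)$.

**Lemma 7.** $\mathbb EQ\le\mathbb E\operatorname{tr}(M^2)$.

*Proof.* Let $T=\nabla^3u$ and $A_{abk}=\psi_{abc}\tau^{cd}H_{dk}$. The tensor $A$ is symmetric in its first two indices. Let $A'_{abk}=A_{akb}$.

Norms and inner products of tensors are taken in the metric $g$, and we set $\rho=\langle A,A'\rangle\le|A|^2$. These scalars are invariant under linear changes of coordinates. So when we evaluate an integrand at a point, we may assume that $g=I$ there. At such a point $M$ is symmetric, with $M_{ak}=\partial_{ak}(L+1)u-\psi_{akc}Y^c$. In particular, $|M|^2=\operatorname{tr}(M^2)$.

*First identity.* By (13), $\partial_aY^k=\delta_b\partial_aB^{bk}-V_{ab}B^{bk}$. Multiply by $-(\tau H)^a_k$ and integrate by parts:
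$$-\mathbb E\langle H,M\rangle=\mathbb E\big[\partial_b(\tau H)^a_k\;\partial_aB^{bk}+Q\big].$$
At a point where $g=I$, equation (11) gives
$$\partial_b(\tau H)^a_k=T_{abk}-A_{abk},\qquad \partial_aB^{bk}=T_{abk}-A_{abk}-A_{akb}.$$
Since $T$ is fully symmetric,
$$-\mathbb E\langle H,M\rangle=\mathbb E\big[|T|^2-3\langle T,A\rangle+|A|^2+\rho+Q\big]. \tag{14}$$

*Second identity.* Differentiate both equations in (11). At a point where $g=I$,
$$\psi_{aaij}=\psi_{iac}\psi_{jac}-V_{ij}+g_{ij}+x^a\psi_{aij},\qquad \partial_{aa}\tau^{ij}=2\psi_{iac}\psi_{jac}-\psi_{aaij}.$$
Applying $L$ entrywise therefore gives
$$L\tau^{ij}=\psi_{iac}\psi_{jac}+V_{ij}-g_{ij}.$$
Pair this with the compactly supported matrix $H\tau H$. The result is $|A|^2+Q-|H|^2$.

On the other hand, integrating by parts replaces the pairing by $-\tau^{ab}\partial_a\tau^{ij}\,\partial_b(H\tau H)_{ij}$. Where $g=I$, this equals
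$$\psi_{ija}\big(2T_{ika}H_{kj}-H_{ik}\psi_{kla}H_{lj}\big)=2\langle T,A\rangle-\rho.$$
Hence
$$\mathbb E\big[|A|^2+\rho-2\langle T,A\rangle+Q-|H|^2\big]=0. \tag{15}$$

*Combining the identities.* Subtracting half of (15) from (14) gives
$$-\mathbb E\langle H,M\rangle=\mathbb E\Big[|T|^2-2\langle T,A\rangle+\tfrac12(|A|^2+\rho)\Big]+\tfrac12\mathbb EQ+\tfrac12\mathbb E|H|^2.$$
Let $\bar A$ be the full symmetrization of $A$. Then $\langle T,A\rangle=\langle T,\bar A\rangle$ and $|\bar A|^2=(|A|^2+2\rho)/3$. So the bracket equals
$$|T-\bar A|^2+\tfrac16(|A|^2-\rho)\ \ge\ 0.$$
Finally, $-\langle H,M\rangle\le\frac12|H|^2+\frac12|M|^2$, and the lemma follows. ∎

### 5.3 Putting it all together

Let $F=L(L+1)u$ with $u\in C_c^\infty$. The commutation rule $\partial_a\delta_k=\delta_k\partial_a-V_{ak}$ gives the Bochner identity
$$\mathbb EF^2=\mathbb E\operatorname{tr}(M^2)+\mathbb E\langle Y,\nabla^2V\,Y\rangle .$$
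For a constant vector $z$, integration by parts gives
$$\mathbb E\langle Y,\nabla^2V\,z\rangle=-\mathbb E[F\,\partial_zV],\qquad \mathbb E\langle z,\nabla^2V\,z\rangle=\mathbb E(\partial_zV)^2.$$
By convexity, $\mathbb E\langle Y+z,\nabla^2V(Y+z)\rangle\ge0$. Combining these facts with Lemma 7,
$$\mathbb EQ\ \le\ \mathbb EF^2-\mathbb E\langle Y,\nabla^2V\,Y\rangle\ \le\ \mathbb E(F-\partial_zV)^2. \tag{16}$$

Since $\nabla^2U_i\succeq0$, equations (13) and (12) and Cauchy–Schwarz give
$$(\mathbb E\,U_iF)^2=\big(\mathbb E\operatorname{tr}(\nabla^2U_i\,\tau H\tau)\big)^2\le D_i\cdot\mathbb E\operatorname{tr}(\nabla^2U_i\,\tau H\tau H\tau).$$
Divide by $D_i$ and sum over $i\ge1$. Because $\sum_{i\ge1}\nabla^2U_i\preceq\nabla^2V$, the sum is at most $\mathbb EQ$. With (16), this proves (4) for these $F$.

Both sides of (4) are continuous in $F\in L^2$, because $U_i$ and $\partial_zV$ are square-integrable. Lemma 6 therefore extends (4) to every $F$ orthogonal to the affine functions.

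To obtain (5), take $F=\partial_zV-\langle\Sigma^{-1}z,x\rangle$. It is orthogonal to the affine functions, since $\mathbb E\,\partial_zV=0$ and $\mathbb E[X\,\partial_zV]=z$. The right side of (4) becomes $z^\top\Sigma^{-1}z$. On the left side, $\mathbb E[U_i\,\partial_zV]=\mathbb E\,\partial_zU_i$. This gives (5). ∎
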